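\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\BR}{\mathbb R}
\newcommand{\BT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bK}{\mathbf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ep}{E^{\rm pol}}
\newcommand{\sE}{s_{\rm E}}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{condition}[theorem]{Condition}
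\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{Ground State Energy of the Unitary Bose Polaron\\ in the Dilute Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We consider an impurity in a three-dimensional repulsive Bose gas of density $\rho$, with the impurity--boson potential at or near a zero-energy resonance. The potentials are not rescaled, and the volume may be sent to infinity before $\rho\to0$. For an infinitely heavy impurity at resonance we prove that the polaron energy is
\[
-(1+o(1))\,\big(36\pi|\ln\rho|\big)^{1/3}\rho^{2/3},
\]
independently of the shape of both potentials. We obtain the explicit universal energy and density profile throughout the crossover around the resonance, also for a mobile impurity whose mass exceeds $m_{\rm c}=\frac{8}{3\sqrt3\pi^2}|\ln\rho|$ boson masses by a fixed factor. This threshold is sharp: below it the Efimov effect drives the rescaled energy to $-\infty$.

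\tableofcontents

\section{Introduction}

An impurity in a Bose gas deforms the gas around it. The impurity together with this cloud is called a Bose polaron. In experiments with cold atoms the impurity--boson scattering length $a_W$ can be tuned through infinity \cite{Hu16,Jor16,Yan20}. At this point, called unitarity, the two-body problem has no length scale, and the weak-coupling formula $4\pi\rho a_W$ for the energy of a heavy impurity diverges. A basic question is what replaces this formula, and whether the answer depends on the details of the interactions.

The existing derivations of polaron models from the many-body Hamiltonian concern couplings for which the deformation of the gas is small. The system is then described by the Bogoliubov--Fr\"ohlich Hamiltonian. On the unit torus in the mean-field regime, this was shown for the spectrum by My\'sliwy and Seiringer \cite{MySe20} and for the dynamics by Lampart and Pickl \cite{LaPi22}. Lampart and Triay \cite{LaTr} treated repulsive potentials in the Gross--Pitaevskii regime. Lampart, Pickl and Spruck \cite{LPS26}, whose work is our starting point, took a step towards the thermodynamic limit by allowing a dense gas to occupy a volume $\rho^\alpha$, $\alpha<1/3$. In all these results the volume is tied to the density.

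For the unitary polaron there are competing predictions. Gross--Pitaevskii theory gives an energy of order $\rho^{2/3}$, with a prefactor that depends on the range of the impurity potential \cite{MYG21}. Levinsen, Pe\~na Ardila, Yoshida and Parish \cite{LPYP21} argued that correlations between the bosons invalidate this description for short-range potentials. They proposed a universal energy of the form $-f(\rho^{1/3}a)\rho^{2/3}$, where $a$ is the boson--boson scattering length, and fitted their Monte Carlo data with a function $f$ that grows like a logarithm. Later simulations \cite{YAMG} supported Gross--Pitaevskii theory at moderate densities and found finite-size effects at the lowest ones. An account of this debate is given in \cite{Rev25}.

In this article we determine the low-density asymptotics from the many-body Schr\"odinger operator, for bounded potentials of finite range and in the thermodynamic limit. The energy is universal, and $f$ grows like the \emph{cube root} of a logarithm, with an explicit constant (Theorem~\ref{thm:energy}). The result covers detunings on both sides of the resonance and includes the recoil of the impurity, up to a sharp critical mass. We also find the density of the cloud (Theorem~\ref{thm:cloud}). It differs from $\rho$ at leading order, so this regime lies beyond the linear coupling of the Fr\"ohlich model.

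Two of the mechanisms behind the result are known in physics. A logarithmically weak repulsion between bosons bound to a static impurity was found in \cite{SYPL18,YSLP18}, see also \cite{CPS18}. A cooperative instability of the polaron caused by the Efimov effect was predicted for light impurities in \cite{CCS21}, using Gaussian trial states. To our knowledge, the asymptotic law and the critical mass below have not appeared before.

The main mathematical difficulty is that the polaron energy is a small difference of two energies proportional to the volume. It cannot be read off from an expansion of the energy per volume. We therefore compare the two exact ground states directly, by operations that change them only near the impurity. Bose--Einstein condensation is neither assumed nor used.

\subsection{Definition of the Model}

\paragraph{Microscopic Hamiltonian.}
We place $N$ bosons and one impurity on the torus $\BT_L=(\BR/L\mathbb Z)^3$ and set $\rho=N/L^3$. In units where $\hbar=1$ and the boson mass is $1/2$, the Hamiltonian is
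\begin{equation}\label{eq:H}
H_N=-\gamma\Delta_x-\sum_{i=1}^N\Delta_{y_i}+\sum_{i<j}V(y_i-y_j)+(1+\gamma+\lambda)\sum_{i=1}^NW(y_i-x)
\end{equation}
on $L^2(\BT_L)\otimes L^2_{\rm sym}(\BT_L^N)$. Here $\gamma=1/m\geq0$, where $m$ is the ratio of the impurity mass to the boson mass. The potential $V$ is repulsive, and $-\Delta+W$ has a zero-energy resonance $u$. The factor $1+\gamma$ compensates for the reduced mass, so that $\lambda=0$ is the unitary point for every $m$.

\paragraph{Polaron Energy and Cloud.}
Let $E_N$ be the ground state energy of $H_N$, and $E_N^0$ that of $N$ bosons without the impurity. The polaron energy is
\[
\Ep=E_N-E_N^0 .
\]
We write $\Psi$ and $\Omega$ for the corresponding normalized ground states. They are strictly positive, of class $C^1$, and invariant under simultaneous translations of all particles. For $\gamma=0$ the last property fixes our choice of $\Psi$. Both energies are also the infima of the quadratic forms over functions without permutation symmetry. The density $n$ of the gas seen from the impurity is defined by
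\[
\int\varphi\, n=\Big\langle\Psi,\sum_i\varphi(y_i-x)\Psi\Big\rangle .
\]

\subsection{Effective Description of the Cloud}

The following heuristics explain the scales and are not used in the proofs. Suppose that the bosons near the impurity have the wave function $\sqrt\rho\,(1+b/|y|)$. Their one-body energy is $-8\pi\rho b-4\pi\rho b^2/a_W$, which at unitarity is unbounded below.

After division by $u$, the radial motion of a boson is free motion on a half-line. Two bosons thus move in a quadrant, and their repulsion acts near its corner. As in the two-dimensional Bose gas \cite{LY01}, the effect of this repulsion is logarithmically small. The recoil of a heavy impurity adds an attraction $-\sE^2/h^2$, where $h$ is the distance from the corner and $\sE$ is the large-mass Efimov exponent (see \cite{NE17} for background). We set
\begin{equation}\label{eq:scales}
\sE=\frac{4\gamma}{\sqrt3\,\pi},\qquad \Lambda=\ln\rho^{-1/3},\qquad b_0=(\Lambda/\rho)^{1/3}.
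\end{equation}
Solving the problem in the quadrant up to the interparticle distance gives the interaction energy $4\pi^3\rho^2b^4\sE\cot(\sE\Lambda)$. With $b=\beta b_0$, $\kappa=b_0/a_W$ and $\tau=\sE\Lambda$, the total energy is $\rho b_0\,e_{\kappa,\tau}(\beta)$, where
\begin{equation}\label{eq:e}
e_{\kappa,\tau}(\beta)=-8\pi\beta-4\pi\kappa\beta^2+4\pi^3g(\tau)\beta^4,\qquad g(\tau)=\tau\cot\tau,\quad g(0)=1 .
\end{equation}
Note that $\rho b_0=\Lambda b_0^{-2}=\rho^{2/3}\Lambda^{1/3}$.

\section{Main Results}

\subsection{Conditions}

\begin{assumption}[Assumptions on the Potentials]\label{ass:pot}
The functions $V,W:\BR^3\to\BR$ are bounded, radial and supported in the closed unit ball. We have $V\geq0$, and $V$ is bounded below by a positive constant near the origin. There is a positive radial solution $u\in H^1_{\rm loc}(\BR^3)$ of $-\Delta u+Wu=0$ with $u(y)=1/|y|$ for $|y|\geq1$.
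\end{assumption}

This assumption is in force throughout. An example is $W=-\frac{\pi^2}4\one_{\{|y|\le1\}}$. The radial equation shows that $u\in C^{1,1}$. We denote by $a>0$ the scattering length of $V$, and set
\[
c_W=-\frac1{4\pi}\int Wu^2=\frac1{4\pi}\int|\nabla u|^2>0 .
\]
For small $\lambda$, let $u_\lambda$ be the regular radial solution of $-\Delta u_\lambda+(1+\lambda)Wu_\lambda=0$, normalized so that $u_\lambda=|y|^{-1}-\alpha_\lambda$ for $|y|\geq1$. Smooth dependence on $\lambda$ and Green's formula, $4\pi\alpha_\lambda=-\lambda\int Wuu_\lambda$, give
\begin{equation}\label{eq:ulambda}
\|u_\lambda-u\|_{C^1(\{|y|\le1\})}=O(\lambda),\qquad \alpha_\lambda=c_W\lambda+O(\lambda^2).
\end{equation}
The impurity--boson scattering length is determined by $1/a_W=\alpha_{\lambda/(1+\gamma)}$.

\begin{condition}[Dilute Limit near Unitarity]\label{con:limit}
Let $\kappa\in\BR$ and $\tau\in[0,\infty]$. A sequence of parameters $(N,L,\gamma,\lambda)$ satisfies Condition~\ref{con:limit}$_{\kappa,\tau}$ if
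\[
\rho\to0,\qquad \rho L^2\to\infty,\qquad c_W\lambda b_0\to\kappa,\qquad \sE\Lambda\to\tau .
\]
\end{condition}

There is no upper bound on $L$. For $\tau<\infty$ the third requirement means $b_0/a_W\to\kappa$.

\subsection{The Polaron Energy}

For $\tau<\pi/2$ the function $e_{\kappa,\tau}$ has a unique minimizer $\beta_*$ in $[0,\infty)$. It satisfies
\begin{equation}\label{eq:beta}
1+\kappa\beta_*=2\pi^2g(\tau)\beta_*^3>0,\qquad
e_*:=e_{\kappa,\tau}(\beta_*)=-4\pi\beta_*-4\pi^3g(\tau)\beta_*^4 .
\end{equation}

\begin{theorem}[Universal Energy and Critical Mass]\label{thm:energy}
Assume Condition~\ref{con:limit}$_{\kappa,\tau}$.
\begin{itemize}
\item[a)] If $0\le\tau<\pi/2$, then
\[
\frac{\Ep}{\rho^{2/3}\Lambda^{1/3}}\longrightarrow\min_{\beta\geq0}\big\{-8\pi\beta-4\pi\kappa\beta^2+4\pi^3g(\tau)\beta^4\big\}.
\]
In particular, at unitarity,
\begin{equation}\label{eq:unitary}
\Ep=-(1+o(1))\Big(36\pi\,\frac{\tan\tau}{\tau}\,|\ln\rho|\Big)^{1/3}\rho^{2/3}.
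\end{equation}
\item[b)] If $\pi/2<\tau\leq\infty$, then $\Ep/(\rho^{2/3}\Lambda^{1/3})\to-\infty$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Part a) follows from the lower bound in Proposition~\ref{prop:lower} and the upper bound in Proposition~\ref{prop:upper}. For $\pi/2<\tau<\pi$ we have $g(\tau)<0$, and b) follows by letting $\beta\to\infty$ in Proposition~\ref{prop:upper}.

Let $\tau\geq\pi$, and let $\gamma_1$ be the value of $\gamma$ for which $\sE\Lambda=2$. By the cases already treated, eventually $\Ep(\gamma_1)<\Ep(0)$ at the same $N,L,\lambda$. Since $H_N$ is affine in $\gamma$, the energy is concave in $\gamma$. Hence $\Ep(\gamma)\leq\Ep(\gamma_1)$ for all $\gamma\geq\gamma_1$.
\end{proof}

\begin{rem}\leavevmode
\begin{itemize}
\item[i)] The theorem holds along every admissible sequence. By a diagonal argument, it therefore applies to the upper and lower limits of $\Ep$ as $L\to\infty$ at fixed $\rho,\gamma,\lambda$.
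\item[ii)] We have $\tau=\frac\pi2\lim m_{\rm c}/m$ with $m_{\rm c}=\frac{8}{3\sqrt3\pi^2}|\ln\rho|\approx0.156\,|\ln\rho|$. The static value $\tau=0$ applies as soon as $m\gg|\ln\rho|$. A fixed finite mass falls under b).
\item[iii)] The potential $V$ does not appear in the limit, and $\ln\rho$ can be replaced by $\ln(\rho a^3)$. As $\kappa\to-\infty$ we have $e_*\sim4\pi/\kappa$, which is the weak-coupling energy $4\pi\rho a_W$.
\item[iv)] We do not treat $\tau=\pi/2$, hard cores or zero-range potentials, and we do not determine the order of $\Ep$ in case b). The corrections to \eqref{eq:unitary} should be only logarithmically small, so we make no claim about its accuracy at experimental densities.
\end{itemize}
\end{rem}

\subsection{The Polaron Cloud}

\begin{theorem}[Density Profile and Contact]\label{thm:cloud}
Assume Condition~\ref{con:limit}$_{\kappa,\tau}$ with $\tau<\pi/2$. Then, in $L^1_{\rm loc}(\BR^3)$,
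\[
\frac{n(b_0z)}{\rho}\longrightarrow\Big(1+\frac{\beta_*}{|z|}\Big)^2,
\qquad
\frac{n(y)}{\rho b_0^2}\longrightarrow\beta_*^2\,u(y)^2 .
\]
\end{theorem}

The proof is given in Section~\ref{sec:cloud}.

\subsection{Notation}

\begin{enumerate}
\item The positive constants $C,c$ do not depend on the member of the sequence. They may depend on $V,W,\kappa,\tau$, and on auxiliary parameters where this is indicated. Asymptotic inequalities hold for all sufficiently late members, with the auxiliary parameters fixed. From now on $\tau<\infty$, so $\gamma\le C/\Lambda$.
\item All functions are real. We write $r=|y|$, $\hat y=y/r$, $B_R=\{r<R\}$ and $V_{ij}=V(y_i-y_j)$. The number of bosons in a set $A$ is $\cN_A$. For a function of several particles, $\nabla$ is the full gradient.
\item We fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[\frac34,\infty)$.
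\item For Lipschitz functions $F$ we use the identity
\begin{equation}\label{eq:IMS}
\langle F\Psi,(H_N-E_N)F\Psi\rangle=\int\Big(\gamma|\nabla_xF|^2+\sum_i|\nabla_iF|^2\Big)\Psi^2 ,
\end{equation}
and its analogue for $\Omega$.
\item We set $d\sigma=u^2dy$, so that $\sigma(B_R)=4\pi R+O(1)$. For $F$ on $B_R^k$, $\|F\|$ is the norm in $L^2(\sigma^k)$, and
\[
\cD(F)=\int_{B_R^k}|\nabla F|^2d\sigma^k,\qquad \cE(F)=\cD(F)+\int_{B_R^k}\sum_{i<j}V_{ij}F^2d\sigma^k .
\]
\item For a pair $(y,y')$ we write $r=h\sin\theta$, $r'=h\cos\theta$, with $0\le\theta\le\pi/2$, and
\[
w_1=\frac1{(1+h)^3}+\frac{\one_{\{\min(r,r')\leq1\}}}{(1+h)^2},\qquad
w_2=\frac1{(1+r)(1+r')}+V(y-y').
\]
Hardy-type bounds for these weights are collected in Appendix~\ref{app:weights}.
\end{enumerate}

\section{Control of the Gas Away from the Impurity}\label{sec:gas}

Let $\xi=(8\pi a\rho)^{-1/2}$ be the healing length. The following proposition contains the information on the surrounding gas that we need.

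\begin{prop}[Density Bounds]\label{prop:density}\leavevmode
\begin{itemize}
\item[a)] For every $0\leq\varphi\in C_c(\BR^3\setminus\{0\})$ we have $\limsup\rho^{-1}\int\varphi(z)\,n(\xi z)\,dz\leq\int\varphi$.
\item[b)] If $\ell\leq L/4$ and $\rho\ell^3\to\infty$, then $\cN_{B_\ell}/(\rho|B_\ell|)\to1$ in $L^1(\Omega^2)$.
\end{itemize}
\end{prop}

\paragraph{Overview of the Method.}
Removing a boson from $\Psi$ cannot produce an energy below $E_{N-1}$. This is the idea behind the Schr\"odinger inequalities of M.~and T.~Hoffmann-Ostenhof \cite{HO77}. We keep track of the kinetic energy that the \emph{other} bosons lose in the removal, which yields the sharp coupling $8\pi a$. The square root of the limiting density is then a subsolution of the Gross--Pitaevskii equation on $\BR^3\setminus\{0\}$. Isolated singularities of the cubic equation are removable in three dimensions \cite{BV80}, so no information about the neighborhood of the impurity is required.

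\subsection{Adding and Removing a Boson}

This subsection uses only that $W$ is bounded and supported in the unit ball. In particular, it applies to $W=0$, and hence to $\Omega$.

\begin{lemma}[Chemical Potential]\label{lem:mu}
We have $\mu:=E_N-E_{N-1}\leq8\pi a\rho\,(1+o(1))$. Moreover, $E_k^0-E_{k-1}^0\leq\mu_0:=\rho\|V\|_1$ for $1\leq k\leq N$.
\end{lemma}

\begin{proof}
The second bound follows by adding a particle with constant wave function. For the first, let $f$ solve $-2\Delta f+Vf=0$ with $f=1-a/r$ for $r\geq1$. This function is positive and radially nondecreasing. For $R>1$, the function $f_R=\min\{1,f/f(R)\}$ satisfies
\[
\int\big(2|\nabla f_R|^2+Vf_R^2\big)=\frac{8\pi a}{1-a/R}.
\]
Multiply the ground state of $H_{N-1}$ by Dyson's factor $\min_{j\geq2}f_R(y_1-y_j)$ \cite{Dys57}. The product has squared norm at least $L^3-N|B_R|$. By \eqref{eq:IMS}, the quadratic form of $H_N-E_{N-1}$ on it is at most $8\pi aN/(1-a/R)+C$. Take the limit along the sequence, and then $R\to\infty$.
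\end{proof}

Let $\Box$ be a cube of side $s$ and $X\in\BR^3$. For a positive symmetric Lipschitz function $\psi$ on $\Box^k$ we define
\begin{align*}
\cF_X(\psi)={}&\int_{\Box^k}\Big(|\nabla_1\psi-X\psi|^2+\sum_{j\geq2}V_{1j}\psi^2\Big)\\
&+\sum_{j\geq2}\int_{\Box^{k-1}}\Big(\min_{p\in\BR^3}\int_\Box|\nabla_j\psi-p\psi|^2dy_1\Big)dy_2\cdots dy_k .
\end{align*}
Set $\mathsf e_X(k)=k\inf_\psi\cF_X(\psi)/\int\psi^2$ and $\mathsf e_X(0)=0$.

\begin{lemma}[Removal Energy in a Cube]\label{lem:cube}\leavevmode
\begin{itemize}
\item[a)] If $k$ is fixed, $s\to\infty$ and $|X|^2s^3$ stays bounded, then $s^3\mathsf e_X(k)\geq8\pi a\,k(k-1)-o(1)$.
\item[b)] For all $s\geq1$, $k$ and $X$ we have $\mathsf e_X(k)\geq c\,k(k-1)s^{-3}-k|X|^2$.
\end{itemize}
\end{lemma}

The proof can be found in Appendix~\ref{app:cube}.

\begin{lemma}[Removal Inequality]\label{lem:removal}
Tile $\BT_L$ by cubes $\Box$ of side $s$. Let $\zeta\in C^\infty(\BT_L)$, $w=\zeta^2$ and $w_\Box(x)=\inf_{y\in\Box}w(y-x)$. Then, with $\langle\,\cdot\,\rangle$ the expectation in $\Psi$,
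\begin{equation}\label{eq:removal}
\sum_\Box\big\langle w_\Box\,\mathsf e_X(\cN_\Box)\big\rangle\leq\int\Big(\big(\mu+|X|^2+C|W|\big)w+\tfrac12\Delta w+X\cdot\nabla w+\gamma|\nabla\zeta|^2\Big)n .
\end{equation}
\end{lemma}

\begin{proof}
We evaluate $\zeta$, $w$ and $W$ at $y_1-x$, and let $H_{N-1}$ act on $(x,y_2,\dots,y_N)$. Integration by parts gives
\[
\int|\nabla_1(\zeta\Psi)|^2=\int w|\nabla_1\Psi-X\Psi|^2+\int\Big(|\nabla\zeta|^2-\tfrac12\Delta w-X\cdot\nabla w-|X|^2w\Big)\Psi^2 .
\]
Thus \eqref{eq:IMS} with $F=\zeta$ shows that $N$ times
\begin{equation}\label{eq:removal2}
\int w\Big(|\nabla_1\Psi-X\Psi|^2+\sum_{j\geq2}V_{1j}\Psi^2\Big)+\langle\zeta\Psi,(H_{N-1}-E_{N-1})\zeta\Psi\rangle
\end{equation}
is at most the right-hand side of \eqref{eq:removal}.

For each cube let $\Theta_\Box=(\int_\Box w\Psi^2dy_1)^{1/2}$. We have $\int_\Box|\nabla_x(\zeta\Psi)|^2dy_1\geq|\nabla_x\Theta_\Box|^2$ and, for $j\geq2$,
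\[
\int_\Box w|\nabla_j\Psi|^2dy_1=|\nabla_j\Theta_\Box|^2+\min_p\int_\Box w|\nabla_j\Psi-p\Psi|^2dy_1 .
\]
Since $\langle\Theta_\Box,(H_{N-1}-E_{N-1})\Theta_\Box\rangle\geq0$, the last term of \eqref{eq:removal2} is bounded below by the sum over $\Box$ and $j$ of the integrals of these minima.

All terms are now nonnegative. On $\{y_1\in\Box\}$ we replace $w$ by $w_\Box$ and keep only the indices $j$ with $y_j\in\Box$. Fix $x$, the set of bosons in $\Box$, and the positions of the others. What remains is $w_\Box\cF_X$, evaluated on a symmetric function of the bosons in $\Box$. By symmetry of $\Psi$, the factor $N\one_\Box(y_1)$ can then be replaced by $\cN_\Box$, which proves the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:density}}

Since $N\to\infty$, we can choose tilings for which $\rho s^3$ converges to any prescribed $\bar k\geq1$. In this case $s\asymp\xi^{2/3}$.

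\paragraph{A Priori Bound.}
Take $\bar k=1$ and $X=0$. Let $d(y)^2=(L/\pi)^2\sum_{l=1}^3\sin^2(\pi y^{(l)}/L)$. This is a smooth function comparable to the squared distance from the origin. Set
\[
w=\Big(\frac{d^2+s^2}{\xi^2}\Big)^5e^{-\sqrt{1+d^2/\xi^2}},\qquad \varpi=\frac1{d^2+s^2}+\frac1{\xi^2}.
\]
Both functions vary by at most a constant factor on a cube. Moreover, $|\Delta w|+|\nabla\sqrt w|^2\leq C\varpi w$ and $\mu+s^{-3}\leq C\varpi$. Lemmas~\ref{lem:cube}b) and \ref{lem:removal} give
\[
s^{-3}\sum_\Box\langle w_\Box\cN_\Box^2\rangle\leq C\sum_\Box\Big\langle w_\Box\big(\varpi_\Box+\one_{\{{\rm dist}(x,\Box)\leq1\}}\big)\cN_\Box\Big\rangle .
\]
By Cauchy--Schwarz, the left-hand side is at most $C\int w\varpi^2+Cs^3(s/\xi)^{10}\leq C/\xi$. A second application of Cauchy--Schwarz, with $\int w\leq C\xi^3$, yields $\int wn\leq C\xi\le C\rho\xi^3$. Hence the measures $\rho^{-1}n(\xi z)\,dz$ are bounded on compact subsets of $\BR^3\setminus\{0\}$. For a) it suffices to show that each of their vague limit points $\nu$ is bounded by Lebesgue measure.

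\paragraph{The Limiting Inequality.}
Fix $t\geq0$, $Z\in\BR^3$ and $\bar k$, and put $X=Z/\xi$. Eventually,
\[
\xi^2\mathsf e_X(k)\geq(2t-2/\bar k)\,k-t^2\rho s^3\qquad\text{for all }k\geq0 .
\]
Indeed, for $k$ larger than some $k_0(t,Z,\bar k)$ this follows from Lemma~\ref{lem:cube}b). For $k\leq k_0$ it follows from part a) of that lemma and $k^2/(\rho s^3)\geq2tk-t^2\rho s^3$.

Insert this bound in \eqref{eq:removal} with the weight $w(y/\xi)$, where $w$ is the square of a function in $C_c^\infty(\BR^3\setminus\{0\})$, and divide by $\rho\xi$. We have $s/\xi\to0$, $\gamma\to0$ and $\limsup\xi^2\mu\leq1$. Passing to the limit, and then letting $\bar k\to\infty$, we obtain
\[
2t\int w\,d\nu-t^2\int w\,dz\leq\int\Big((1+|Z|^2)w+\tfrac12\Delta w+Z\cdot\nabla w\Big)d\nu .
\]
Take for $w$ the translates of a mollifier supported in $B_\delta$. The mollified measure $\nu_\delta$ is a smooth function on $\{|z|>\delta\}$ and satisfies
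\[
2t\nu_\delta-t^2\leq(1+|Z|^2)\nu_\delta+\tfrac12\Delta\nu_\delta-Z\cdot\nabla\nu_\delta
\]
for all $t\ge0$ and $Z$. At a point where $\nu_\delta>0$, the choice $t=\nu_\delta$, $Z=\nabla\nu_\delta/(2\nu_\delta)$ gives $\Delta\sqrt{\nu_\delta}\geq\nu_\delta^{3/2}-\nu_\delta^{1/2}$. By Kato's inequality, $f_\delta=(\sqrt{\nu_\delta}-1)_+$ satisfies $\Delta f_\delta\geq f_\delta^3$ in the sense of distributions on $\{|z|>\delta\}$.

\paragraph{Removal of the Singularity.}
Let $2\delta\le r\le R/2$. Choose a standard cutoff $\varsigma$ that equals one on $\{2r\leq|z|\leq R\}$ and is supported in $\{r\leq|z|\leq2R\}$. By scaling, $|\nabla\varsigma|^2+|\Delta\varsigma|$ is bounded in $L^{3/2}$, uniformly in $r$ and $R$. H\"older's inequality gives
\begin{equation}\label{eq:BV}
\int\varsigma^3f_\delta^3\leq\int f_\delta\,|\Delta(\varsigma^3)|\leq C\Big(\int_{\{r<|z|<2r\}\cup\{R<|z|<2R\}}\varsigma^3f_\delta^3\Big)^{1/3}.
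\end{equation}
It follows first that $\int_{|z|>4\delta}f_\delta^3\leq C$. Hence, for small $\delta$, there is an $r\in[4\delta,\sqrt\delta/2]$ with $\int_{r<|z|<2r}f_\delta^3\leq C/|\ln\delta|$. Using this $r$ in \eqref{eq:BV} and letting $R\to\infty$, we find $\int_{|z|>\sqrt\delta}f_\delta^3\leq C|\ln\delta|^{-1/3}$. Since $\nu_\delta\le(1+f_\delta)^2$, the limit $\delta\to0$ proves a).

\paragraph{The Gas without Impurity.}
Apply Lemmas~\ref{lem:mu} and \ref{lem:removal} with $W=0$, $w=1$ and $X=0$. By translation invariance, $\langle\xi^2\mathsf e_0(\cN_\Box)\rangle\leq\bar k+o(1)$ and $\langle\cN_\Box\rangle=\bar k+o(1)$ in the state $\Omega$. By Lemma~\ref{lem:cube} there is a $k_0\geq\bar k$ such that
\[
\xi^2\mathsf e_0(k)-2k+\bar k+k/\bar k\geq
\begin{cases}(k-\bar k)^2/\bar k-o(1),&k\leq k_0,\\ k,&k>k_0.\end{cases}
\]
At $k=\cN_\Box$ the left-hand side has expectation at most $1+o(1)$. Thus $\langle|\cN_\Box-\bar k|\rangle\leq\bar k^{1/2}+1+o(1)$. We sum over the cubes contained in $B_\ell$. The cubes that meet its boundary contain $o(\rho\ell^3)$ bosons on average. Letting $\bar k\to\infty$ proves b). \qed

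\section{The Effective Interaction near the Impurity}\label{sec:inner}

In this section we derive the quartic term of \eqref{eq:e}. The vector field $v=\nabla u/u$ is bounded and Lipschitz, and $\dv v+|v|^2=W$. For $R\geq4$ we set $v_R=\chi(r/R)v$. After division by the resonance function, the recoil of the impurity becomes a pair potential. A term of the same origin produces the logarithm in the energy expansion of \cite{LaTr}. We are led to the form
\[
\cQ(F)=\cE(F)-2\gamma\int_{B_R^k}\sum_{i<j}v_R(y_i)\cdot v_R(y_j)\,F^2d\sigma^k .
\]

\subsection{The Recoil Corrector}

The recoil potential has zero angular mean and contributes at second order in $\gamma$. To extract this contribution we define
\[
\mathsf k(t)=\frac1{\sin t}-\frac2\pi\Big(1+\Big(\frac\pi2-t\Big)\cot t\Big),\qquad K(y,y')=\mathsf k(2\theta)\,\hat y\cdot\hat y',
\]
and
\[
K_R=\chi(r/R)\chi(r'/R)\big(1-\chi(h/4)\big)K,\qquad \bK=\sum_{i<j}K_R(y_i,y_j).
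\]
Let $\cL=\sum_i(\Delta_i+2v(y_i)\cdot\nabla_i)$, which is formally symmetric in $L^2(\sigma^k)$.

\begin{lemma}[Properties of the Corrector]\label{lem:K}\leavevmode
\begin{itemize}
\item[a)] We have $|K|\leq Crr'/h^2$, $|\nabla K_R|\leq C/(1+h)$ and $|\nabla K|^2=h^{-2}A(\theta,\hat y\cdot\hat y')$. The function $A$ is bounded and Lipschitz, and its mean over $(0,\frac\pi2)\times S^2\times S^2$ is $16/(3\pi^2)$.
\item[b)] The function $\cR=\cL K_R+2v_R(y)\cdot v_R(y')$ can be written as $\cR'+\cR''$, where both terms are odd in $y$, $|\cR'|\leq Cw_1$ and $|\cR''|\leq CR^{-2}$.
\item[c)] For $F=e^{\gamma\bK}F_1$,
\begin{equation}\label{eq:conj}
\cQ(F)=\int e^{2\gamma\bK}\Big(|\nabla F_1|^2+\Big[\sum_{i<j}\big(V_{ij}-\gamma\cR(y_i,y_j)\big)-\gamma^2|\nabla\bK|^2\Big]F_1^2\Big)d\sigma^k .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
The function $\mathsf k$ is smooth on $[0,\pi]$ and symmetric about $\pi/2$. Direct computation gives
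\[
\mathsf k(t)=\frac t2+O(t^2),\qquad-\mathsf k''+\frac{2\mathsf k}{\sin^2t}=\frac1{\sin t},\qquad\int_0^\pi\frac{\mathsf k}{\sin t}\,dt=\frac4\pi .
\]
For the integral, use the antiderivative $(1-2t/\pi-\cos t)/\sin t$. With $t=2\theta$ we have
\[
A=4\mathsf k'(t)^2(\hat y\cdot\hat y')^2+\frac{4\mathsf k(t)^2}{\sin^2t}\big(1-(\hat y\cdot\hat y')^2\big).
\]
Its mean is $\frac4{3\pi}\int_0^\pi(\mathsf k'^2+2\mathsf k^2/\sin^2t)\,dt=\frac4{3\pi}\cdot\frac4\pi$. This proves a).

Let $v_0=-y/r^2$, so that $v=v_0$ for $r\geq1$ and $\Delta+2v_0\cdot\nabla=\partial_r^2+r^{-2}\Delta_{S^2}$. The equation for $\mathsf k$ says that $\cL K+2v(y)\cdot v(y')$ vanishes if $v$ is replaced by $v_0$ throughout. For $r\leq r'$, the function $K$ is $y\cdot\hat y'/r'$ times a smooth function of $r/r'$ that equals one at zero. Hence $K$ is locally $C^{1,1}$ on $\{h>0\}$, and $\nabla_yK+v_0(y')=O(r/r'^2)$. For $r\leq1$ and $h\geq3$ we obtain
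\[
\cL K+2v(y)\cdot v(y')=2(v-v_0)(y)\cdot\big(\nabla_yK+v_0(y')\big)=O(h^{-2}),
\]
and likewise for $r'\leq1$. On $\{h\leq3\}$, $\cR$ is bounded. We collect in $\cR''$ the terms in which a derivative falls on $\chi(r/R)$ or $\chi(r'/R)$. This gives b).

For c), write $-2v_R\cdot v_R=\cL K_R-\cR$, integrate by parts and complete the square. There are no boundary terms, because $\nabla_i\bK=0$ near $|y_i|=R$.
\end{proof}

\subsection{A Fixed Number of Bosons}

\begin{lemma}[Few-Body Energy]\label{lem:few}
Fix $k\geq2$. Let $\Lambda\to\infty$ and $\sE\Lambda\to\tau<\pi/2$. Then, uniformly in $4\leq R\leq e^\Lambda$ and $F\in H^1(B_R^k)$,
\[
\cQ(F)\geq\Big(\frac\pi4\,g(\tau)\,k(k-1)-o(1)\Big)\frac{\|F\|^2}{\Lambda R^2}.
\]
\end{lemma}

\begin{proof}
Constants may depend on $k$. Fix $\tau_1\in(\tau,\pi/2)$. Let $\eps\in(0,1/2)$ be so small that $(1+2\eps)(1+\eps)\tau^2<(1-\eps)\tau_1^2$ and $\tau_1+\eps<\pi/2$. If $\eps R\leq4$, then $\cE(F)\geq c_\eps\|F\|^2$ by Lemma~\ref{lem:weights}b), while the recoil potential is $O(\gamma)$. We may thus assume $\eps R>4$.

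Write $F=e^{\gamma\bK}F_1$ with $\|F_1\|=1$, and note that $e^{\gamma\bK}=1+O(\gamma)$. We call a term \emph{negligible} if it is bounded by $o(1)\big(\cE(F_1)+\Lambda^{-1}R^{-2}\big)$.

\emph{Step 1: Reduction to the nearest pair.}
In \eqref{eq:conj}, the terms $\gamma\cR'$ are negligible by Lemma~\ref{lem:weights}b). Since $\cR''$ has mean zero, the Poincar\'e inequality of Lemma~\ref{lem:weights}a) gives
\[
\gamma\Big|\int e^{2\gamma\bK}\cR''F_1^2\,d\sigma^k\Big|\leq C\gamma R^{-2}\big(\gamma+R\,\cD(F_1)^{1/2}\big),
\]
which is also negligible.

For a pair $i<j$, let $s_{ij}=\min\{\eps R,\,r_l:l\neq i,j\}$. When $r_i,r_j\geq1$, write $r_i-1=\tilde h\sin\tilde\theta$ and $r_j-1=\tilde h\cos\tilde\theta$. Set
\[
Z_{ij}=\{r_i,r_j\geq1,\ 1\leq\tilde h\leq s_{ij}-1\},\qquad \tilde A=A(\tilde\theta,\hat y_i\cdot\hat y_j).
\]
On $Z_{ij}$ the bosons $i,j$ are the two nearest to the origin. These sets are therefore disjoint up to null sets. Let $r_*$ be the value of $s_{ij}$ for the nearest pair. We claim that
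\begin{equation}\label{eq:nearest}
|\nabla\bK|^2\leq(1+\eps)\sum_{i<j}\one_{Z_{ij}}\frac{\tilde A}{\tilde h^2}+C_\eps\sum_{i<j}w_1(y_i,y_j)+\frac{C_\eps}{(1+r_*)^2}.
\end{equation}
Indeed, every pair except the nearest one has $h\geq r_*$. For the nearest pair, on $Z_{ij}$ we use $h\geq\tilde h$ and $|\theta-\tilde\theta|\leq C/h$. Outside $Z_{ij}$ we have $\min(r_i,r_j)\leq1$, or $\tilde h\leq1$, or $h\geq r_*-1$, and we use $|\nabla K_R|\le C/(1+h)$.

Since $\gamma^2\Lambda\to0$, Lemma~\ref{lem:weights}b) and c) show that the last two terms of \eqref{eq:nearest} give negligible contributions. Up to negligible terms,
\begin{equation}\label{eq:few1}
\cQ(F)\geq\eps\,\cE(F_1)+\sum_{i<j}\int_{Z_{ij}}\Big((1-\eps)|\nabla F_1|^2-(1+2\eps)\gamma^2\frac{\tilde A}{\tilde h^2}F_1^2\Big)d\sigma^k .
\end{equation}

\emph{Step 2: The radial problem.}
Fix $i<j$ and the other coordinates, with $s_{ij}\geq2$. Let $T=\ln(s_{ij}-1)\leq\Lambda$. On $Z_{ij}$ we have $d\sigma^2=\tilde h\,d\tilde h\,d\tilde\theta\,d\hat y_i\,d\hat y_j$, and the angular variables have total measure $8\pi^3$. Let $f(t)$ be the angular mean of $F_1$ at $\tilde h=e^t$.

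Since $r_i,r_j\leq2\tilde h$, the Poincar\'e inequality in the angles bounds $\int\tilde h^{-2}|F_1-f|^2$ by $C\int|\nabla F_1|^2$, both integrals being over $Z_{ij}$. Hence we can replace $F_1^2$ by $(1+\eps)f^2$ in the negative term of \eqref{eq:few1}, with a negligible error. The mean of $\gamma^2\tilde A$ is $\sE^2$. The integral over $(y_i,y_j)$ is then at least
\[
(1-\eps)\,8\pi^3\int_0^T\big(f'^2-\tau_1^2\Lambda^{-2}f^2\big)dt .
\]
The function $\mathsf w(t)=\tau_1\Lambda^{-1}\cot(\tau_1t/\Lambda+\eps)$ solves $\mathsf w'+\mathsf w^2=-\tau_1^2\Lambda^{-2}$. Expanding $\int(f'-\mathsf wf)^2\geq0$ gives
\[
\int_0^T\big(f'^2-\tau_1^2\Lambda^{-2}f^2\big)dt\geq\frac{\tau_1\cot(\tau_1+\eps)}{\Lambda}f(T)^2-\frac{C_\eps}\Lambda f(0)^2 .
\]
The trace inequality gives $f(0)^2\leq C\int_{B_4^2}(|\nabla F_1|^2+F_1^2)d\sigma^2$. By Lemma~\ref{lem:weights}b), the last term is negligible after integration over the other coordinates.

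\emph{Step 3: The boundary value.}
We keep $f(T)^2$ only when $s_{ij}=\eps R$. In this case $T>1$. Let $\bar F$ be the mean of $F_1$ over $(y_i,y_j)\in B_R^2$. By Lemma~\ref{lem:weights}a),
\[
|f(T)-\bar F|^2\leq C\int_{T-1}^T\big(f'^2+|f-\bar F|^2\big)dt\leq C_\eps\int_{B_R^2}|\nabla F_1|^2d\sigma^2 .
\]
Using that lemma again, together with $\sigma(B_R)=4\pi R(1+O(\eps))$, we obtain
\[
f(T)^2\geq\frac{1-C\eps}{(4\pi R)^2}\int_{B_R^2}F_1^2\,d\sigma^2-C_\eps\int_{B_R^2}|\nabla F_1|^2d\sigma^2 .
\]
By \eqref{eq:smallball}, the integral of $F_1^2$ over $\{s_{ij}<\eps R\}$ is at most $C\eps(1+R^2\cD(F_1))$. Summing over the pairs, we conclude that up to negligible terms
\[
\cQ(F)\geq\eps\,\cE(F_1)+(1-C\eps)\,\tau_1\cot(\tau_1+\eps)\,\frac{\pi k(k-1)}{4\Lambda R^2}.
\]
The term $\eps\,\cE(F_1)$ absorbs the errors $o(1)\cE(F_1)$. Let $\eps\to0$ and then $\tau_1\downarrow\tau$.
\end{proof}

\subsection{An Arbitrary Number of Bosons}

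We return to the torus. From now on $r_i=|y_i-x|$, and a subscript $i$ on a one-body function denotes evaluation at $y_i-x$. For fixed $M\geq1$ let
\begin{equation}\label{eq:R1}
R_1=Mb_0/\Lambda,\qquad\text{so that}\qquad R_1\le e^\Lambda,\quad \frac1{\Lambda R_1^2}=\frac{\rho b_0}{M^2}.
\end{equation}
Let $\cN_{\rm in}$ be the number of bosons with $r_i<R_1$, and set
\begin{align*}
\cT&=\int\Big(|\nabla_x\Psi|^2+\sum_iW_i\Psi^2\Big),\\
\cE_{\rm in}&=\int\Big(\sum_{i:\,r_i<R_1}u_i^2\,|\nabla_i(\Psi/u_i)|^2+\sum_{i<j:\,r_i,r_j<R_1}V_{ij}\Psi^2\Big).
\end{align*}
The next proposition replaces the quartic energy by its tangent, which is a one-body potential. Large particle numbers are treated by superadditivity, as in \cite{LY98}. The kinetic energy of the impurity cannot be shared among groups of bosons, so we let it act on the nearest ones only.

\begin{prop}[Linearization of the Interaction]\label{prop:inner}
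Let $\tau<\pi/2$ and $0<g_1<g(\tau)$. There is an $\eps\in(0,1/3)$ such that for all fixed $M\geq1$ and $t>0$, eventually
\[
\gamma\cT+(1-2\eps)\cE_{\rm in}\geq\frac1{\Lambda R_1^2}\Big(t\,\langle\cN_{\rm in}\rangle-\frac{(t+C)^2}{\pi g_1}\Big).
\]
The constant $C$ does not depend on $M$, $t$ or $g_1$.
\end{prop}

\begin{proof}
Choose $\eps$ such that $\tau'=\tau/(1-3\eps)<\pi/2$ and $(1-3\eps)g(\tau')>g_1$. Let $p$ be a large fixed integer, and let $r_{(p+1)}$ be the $(p+1)$-st smallest of the $r_i$. The radius
\[
R=\min\{R_1,\max\{4,r_{(p+1)}\}\}
\]
is a $1$-Lipschitz function of $x$. Let $k$ be the number of bosons with $r_i<R$.

For a Lipschitz vector field $X$ we have $\int|\nabla_x\Psi|^2\geq\int(-\dv_xX-|X|^2)\Psi^2$. We take $X=-\sum_iv_R(y_i-x)$. Both $\dv v_R+|v_R|^2-W$ and $\partial_Rv_R$ are bounded by $CR^{-2}\one_{B_R}$. Therefore
\begin{equation}\label{eq:recoil}
\gamma\cT\geq-\int\Big(2\gamma\sum_{i<j}v_R(y_i-x)\cdot v_R(y_j-x)+\frac{Ck}{\Lambda R^2}\Big)\Psi^2 ,
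\end{equation}
with $C$ independent of $p$. We add $(1-3\eps)\cE_{\rm in}$ to the right-hand side, fix $x$, and distinguish three regions.

\begin{itemize}
\item[i)] $\cN_{\rm in}\leq p$. Here $R=R_1$ and $k=\cN_{\rm in}$. Fix the set of inner bosons and the positions of the others. Apply Lemma~\ref{lem:few}, with $\gamma/(1-3\eps)$ in place of $\gamma$, to $\Psi$ divided by the product of the inner $u_i$. This bounds the sum below by the integral of $(\Lambda R_1^2)^{-1}\Psi^2$ times
\[
\frac\pi4g_1k^2-Ck\geq tk-\frac{(t+C)^2}{\pi g_1}.
\]
For $k\le1$ the same bound is immediate.
\item[ii)] $4<r_{(p+1)}<R_1$. Fix the labels of the $p$ nearest bosons and the positions of the others. Then $R$ is fixed, and the $p$ nearest bosons range over $B_R^p$. Lemma~\ref{lem:few} gives the lower bound $(\Lambda R^2)^{-1}(\frac\pi4g_1p^2-Cp)$, which is nonnegative for large $p$.
\item[iii)] $r_{(p+1)}<4$. The potential in \eqref{eq:recoil} is $O(k^2/\Lambda)$. Cover $B_4$ by finitely many sets on which $V(y-y')\geq c$. The interaction of the $k>p$ bosons in $B_4$ is then at least $ck^2-Ck$. Hence the sum is nonnegative for large $p$.
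\end{itemize}

On $\{\cN_{\rm in}>p\}$ we finally use the remaining term $\eps\,\cE_{\rm in}$. Split the inner bosons into $\lfloor\cN_{\rm in}/p\rfloor\geq\cN_{\rm in}/(2p)$ groups of $p$, and drop all other terms. Lemma~\ref{lem:few} with $\gamma=0$ gives the lower bound $\frac{\pi}{16}\eps(p-1)\cN_{\rm in}/(\Lambda R_1^2)$. For large $p$ this is at least $t\cN_{\rm in}/(\Lambda R_1^2)$.
\end{proof}

\section{Lower Bound}\label{sec:lower}

\subsection{Comparison with the Gas without Impurity}

To compare with $E_N^0$, we delete the excess bosons of the cloud at random. The construction is a form of geometric localization \cite{Lew11}.

\begin{lemma}[Thinning]\label{lem:thin}
Let $\mathsf p:\BT_L\to[0,1]$ be Lipschitz, $\mathsf p_i=\mathsf p(y_i)$ and $\Phi\in H^1(\BT_L^N)$. Then
\[
\int\Big(\sum_i|\nabla_i(\mathsf p_i\Phi)|^2+\sum_{i<j}\mathsf p_i^2\mathsf p_j^2V_{ij}\Phi^2\Big)\geq\int\Big(E_N^0-\mu_0\sum_i(1-\mathsf p_i^2)\Big)\Phi^2 .
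\]
\end{lemma}

\begin{proof}
For $I\subset\{1,\dots,N\}$ set $\Phi_I=\Phi\prod_{i\in I}\mathsf p_i\prod_{i\notin I}(1-\mathsf p_i^2)^{1/2}$. By Lemma~\ref{lem:mu}, the energy of $\Phi_I$ in the variables $(y_i)_{i\in I}$ is at least $(E_N^0-\mu_0(N-|I|))\int\Phi_I^2$. Sum over $I$.
\end{proof}

\begin{prop}[Lower Bound]\label{prop:lower}
Let $\tau<\pi/2$, $b=\beta_*b_0$ and $\delta>0$. There are $M\geq1$, $\eps>0$ and radial functions $\phi\geq1$ such that, with $\Upsilon=\sqrt n/\phi$, eventually
\begin{equation}\label{eq:lower}
\Ep\geq\rho b_0(e_*-\delta)+\frac\eps2\int_{r<R_1}\phi^2|\nabla\Upsilon|^2+\int_{r>R_1}(\phi^2-1)|\nabla\Upsilon|^2 .
\end{equation}
Moreover, $\phi=(1+o(1))bu$ on $B_{R_1}$, and $\phi-1=(1+o(1))b/r$ on $\{R_1\leq r\leq Db\}$ for every fixed $D$.
\end{prop}

\begin{proof}
Fix $M$, $g_1<g(\tau)$ and a small $\eta>0$, and take $\eps$ from Proposition~\ref{prop:inner}. Let $\omega=\sqrt{2\mu_0}$, which is a constant multiple of $1/\xi$. By Proposition~\ref{prop:density}a), we can choose $\ell\in[\eta/\omega,2\eta/\omega]$ such that the mean of $n$ over the sphere $\{r=\ell\}$ is at most $\rho(1+o(1))$. Note that $R_1\ll b\ll\ell\ll L$. Define
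\[
\phi=\begin{cases}
bu_\lambda+\dfrac{1+b\alpha_\lambda}{2(R_1-1)}\,\dfrac{(r-1)_+^2}{r},&r\leq R_1,\\[2ex]
1+\dfrac{b'}r\,\dfrac{\sin\omega(\ell-r)}{\sin\omega(\ell-R_1)},&R_1\leq r\leq\ell,\\[2ex]
1,&r\geq\ell,
\end{cases}
\]
where $b'=b+O(R_1)$ makes $\phi$ continuous. By \eqref{eq:ulambda} we have $b\alpha_\lambda\to\kappa\beta_*$. The stated properties of $\phi$ follow. On $B_{R_1}$ we also have $\phi\to\infty$ uniformly and $|\nabla\ln(\phi/u)|\leq C/b$.

Let $q=(-\Delta\phi+(1+\lambda)W\phi)/\phi$, understood as a measure. For each $i$,
\[
\int\big(|\nabla_i\Psi|^2+(1+\lambda)W_i\Psi^2\big)=\int\phi_i^2|\nabla_i(\Psi/\phi_i)|^2+\int q_i\Psi^2 .
\]
Apply Lemma~\ref{lem:thin} for each $x$, with $\mathsf p=1/\phi(\,\cdot-x)$, and subtract the result from $E_N$. This gives
\begin{align}
\Ep\geq{}&\gamma\cT+\sum_i\int(\phi_i^2-1)|\nabla_i(\Psi/\phi_i)|^2+\sum_{i<j}\int(1-\phi_i^{-2}\phi_j^{-2})V_{ij}\Psi^2\nonumber\\
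&+\int\big(q-\mu_0(1-\phi^{-2})\big)n .\label{eq:lower1}
\end{align}

Consider first the last term. On $\{R_1<r<\ell\}$ we have $q=2\mu_0(1-\phi^{-1})\geq\mu_0(1-\phi^{-2})$. At $r=R_1$ the derivative of $r\phi$ jumps down from the value one, which gives a positive contribution. On $B_{R_1}$ we use $\mu_0=o(1/(bR_1))$, and at $r=\ell$ we use the choice of $\ell$. Altogether,
\begin{equation}\label{eq:lower2}
\int\big(q-\mu_0(1-\phi^{-2})\big)n\geq-\frac{1+\kappa\beta_*+o(1)}{bR_1}\langle\cN_{\rm in}\rangle-4\pi\rho b\big(1+C\eta^2+o(1)\big).
\end{equation}

Next, for $r_i<R_1$, the bound on $\nabla\ln(\phi/u)$ gives
\[
(\phi_i^2-1)|\nabla_i(\Psi/\phi_i)|^2\geq\frac\eps2\phi_i^2|\nabla_i(\Psi/\phi_i)|^2+(1-2\eps)u_i^2|\nabla_i(\Psi/u_i)|^2-\frac{C_\eps}{b^2}\Psi^2 .
\]
The last term can be included in the error of \eqref{eq:lower2}. The function $\Upsilon(y)$ is the $L^2$-norm of $\sqrt N\,\Psi/\phi_1$ over the configurations with $y_1-x=y$. By Cauchy--Schwarz, the first term and the kinetic terms with $r_i>R_1$ therefore dominate the two integrals in \eqref{eq:lower}.

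The rest of the first line of \eqref{eq:lower1} is at least $\gamma\cT+(1-2\eps)\cE_{\rm in}$. We apply Proposition~\ref{prop:inner} with
\[
t=M(1+\kappa\beta_*)/\beta_*+1=2\pi^2g(\tau)\beta_*^2M+1 .
\]
By \eqref{eq:R1}, this compensates the term proportional to $\langle\cN_{\rm in}\rangle$ in \eqref{eq:lower2}. The remaining constant is
\[
-\rho b_0\Big(4\pi\beta_*(1+C\eta^2)+\frac{(2\pi^2g(\tau)\beta_*^2+C/M)^2}{\pi g_1}+o(1)\Big).
\]
By \eqref{eq:beta}, it exceeds $\rho b_0(e_*-\delta)$ if $\eta$, $1/M$ and $g(\tau)-g_1$ are small enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cloud}}\label{sec:cloud}

The variational principle gives $\Ep(\lambda+\lambda')\leq\Ep(\lambda)+\lambda'\int Wn$. Take $\lambda'=\kappa'/(c_Wb_0)$, apply Theorem~\ref{thm:energy}a), and let $\kappa'\to0$ from both sides. Since $\partial_\kappa e_*=-4\pi\beta_*^2$, we obtain
\begin{equation}\label{eq:contact}
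\int Wn=\rho b^2\Big(\int Wu^2+o(1)\Big),\qquad b=\beta_*b_0 .
\end{equation}

Fix $D$ and $\delta$. By Theorem~\ref{thm:energy}a), the two integrals in \eqref{eq:lower} add up to at most $2\delta\rho b_0$. Thus
\[
I_1:=\int_{B_{R_1}}|\nabla\Upsilon|^2d\sigma\leq\frac{C\delta\rho}{\eps b},\qquad
I_2:=\int_{B_{Db}\setminus B_{R_1}}|\nabla\Upsilon|^2d\sigma\leq\frac{C\delta\rho}{b}.
\]
Let $\Upsilon_1$ be the mean of $\Upsilon$ over the unit sphere. By \eqref{eq:basic}, we have $\Upsilon-\Upsilon_1=o(\sqrt\rho)$ in $L^2(B_s)$ for every fixed $s$. Since $n=\phi^2\Upsilon^2$ and $\int Wu^2\neq0$, \eqref{eq:contact} forces $\Upsilon_1^2/\rho\to1$. This proves the second limit.

Splitting the radial integral at $R_1$ in the proof of \eqref{eq:basic} gives
\[
\int_{B_{Db}}|\Upsilon-\Upsilon_1|^2d\sigma\leq CDb\,(R_1I_1+DbI_2)\leq C_D(\delta+o(1))\rho b .
\]
Hence $\int_{B_{Db}}|\sqrt n-\Upsilon_1\phi|^2\leq C_D(\delta+o(1))\rho b^3$. Since $\phi(b_0z)\to1+\beta_*/|z|$ in $L^2_{\rm loc}$ and $\delta$ is arbitrary, the first limit follows. \qed

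\section{Upper Bound}\label{sec:upper}

\begin{prop}[Upper Bound]\label{prop:upper}
Let $\tau<\pi$. For every $\beta>0$ we have $\limsup\Ep/(\rho b_0)\leq e_{\kappa,\tau}(\beta)$.
\end{prop}

\paragraph{Overview of the Method.}
We form the cloud by moving the bosons of $\Omega$ towards the impurity with a radial change of variables, and then insert short-range correlations. The extensive part of the energy cancels by \eqref{eq:IMS}. The local kinetic energy of $\Omega$ is so small that the bosons of the cloud can be treated as independent.

\subsection{The Trial State}

We use coordinates relative to the impurity, in which $\nabla_x=-\sum_i\nabla_i$. Fix $\beta$ and a large $D$, and put $b=\beta b_0$, $\ell=Db$ and $R_0=b\Lambda^{-8}$. Constants may depend on $\beta$ and $D$, except that terms written as $O(1/D)$ are uniform in $D$.

\paragraph{The Profile.}
Fix $0\leq\eta\in C_c^\infty((\frac12,\frac34))$, $\eta\ne0$, and set
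\[
\psi(t)=\big(1-t\chi(Dt)\big)\chi(t/D)-c_0\,\eta(t/D).
\]
Let $\phi=bu$ on $B_1$ and $\phi=1+(b/r)\psi(r/b)$ elsewhere. Then $\phi=bu$ for $r\leq b/(2D)$, and $\phi=1$ for $r\geq3\ell/4$. For bounded $c_0$,
\[
\int(\phi^2-1)=8\pi b^3D^2\Big(\int_0^\infty t\,(\chi-c_0\eta)\,dt+O(1/D)\Big)+O(b^2).
\]
For large $D$ we can thus choose $c_0$, bounded uniformly in $D$, such that this integral vanishes. We then have $\phi\asymp b/(1+r)$ and $|\nabla\phi|/\phi\leq C/(1+r)$ on $B_\ell$. Since $\psi(0)=1$ and $\psi'(0)=-1$,
\[
\int\phi\,(-\Delta+W)\phi=-4\pi b\int_0^\infty(t+\psi)\psi''dt=4\pi b\Big(-2+\int_0^\infty\psi'^2dt\Big),
\]
and the last integral is $O(1/D)$. The function $q=(1+\gamma)(-\Delta\phi+W\phi)/\phi+\lambda W$ is supported in $B_\ell$ and satisfies
\begin{equation}\label{eq:q}
|q|\leq C\big(b^{-2}+b^{-1}\one_{B_1}\big),\qquad \int q\phi^2=b_0\big(-8\pi\beta-4\pi\kappa\beta^2+O(1/D)+o(1)\big).
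\end{equation}

\paragraph{The Change of Variables.}
Let $S(y)=\mathsf s(r)\hat y$ with $\frac{4\pi}3\mathsf s(r)^3=\int_{B_r}\phi^2$. This map has Jacobian $\phi^2$ and is the identity for $r\geq3\ell/4$. On $B_\ell$, both $\mathsf s/r$ and $\mathsf s'=\phi^2r^2/\mathsf s^2$ are comparable to $(b/(1+r))^{2/3}$. We let $S$ act on every boson. It then maps the measure $dP=\prod_i\phi(y_i)^2dy_i$ to Lebesgue measure.

To bound the number of bosons in the cloud, we set
\[
\Xi=\chi\Big(\frac1{100\rho|B_\ell|}\sum_i\chi\Big(\frac{r_i}{2\ell}\Big)^2\Big),\qquad G=\Xi\cdot(\Omega\circ S).
\]
Moving a boson within $B_\ell$ does not change $\Xi$. We have $\rho\ell^3\asymp\Lambda$, so $\cN_{B_\ell}\leq C\Lambda$ on the support of $\Xi$. By Proposition~\ref{prop:density}b), $\Xi=1$ with $\Omega^2$-probability tending to one. By Cauchy--Schwarz,
\begin{equation}\label{eq:Xi}
\int\Big(\sum_i|\nabla_i\Xi|\Big)^2\Omega^2\leq\frac{C}{\Lambda b^2}\int\cN_{B_{2\ell}}\Omega^2\leq\frac C{b^2}.
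\end{equation}
The kinetic energy density of $\Omega$ is constant in space and at most $E_N^0/L^3\leq C\rho^2$. With $\cD_\ell(F)=\sum_i\int\one_{B_\ell}(y_i)|\nabla_iF|^2dP$, it follows that
\begin{equation}\label{eq:DG}
\cD_\ell(G)\leq C\rho^2\int_{B_\ell}\Big(\frac b{1+r}\Big)^{10/3}dy\leq C\Lambda^2b^{-8/3}.
\end{equation}
Since $\sum_i\nabla_i\Omega=0$, we have $\sum_i\nabla_i(\Omega\circ S)=\sum_i(S'(y_i)^{\mathsf T}-1)(\nabla_i\Omega)\circ S$, where $S'$ is the Jacobi matrix. Only bosons in $B_\ell$ contribute to this sum. By \eqref{eq:Xi} and the estimate used in \eqref{eq:DG},
\begin{equation}\label{eq:PG}
\int\Big|\sum_i\nabla_iG\Big|^2dP\leq Cb^{-2}+C\Lambda^3b^{-8/3}.
\end{equation}

\paragraph{The Correlations.}
Let $j(t)=\sin(\tau t)/\sin\tau$ on $[0,1]$, with $j(t)=t$ if $\tau=0$. Extend $j$ by zero for $t\leq0$ and by one for $t\geq1$. Then $\int_0^1(j'^2-\tau^2j^2)=g(\tau)$. We set
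\[
j_0(h)=j\Big(\frac{\ln h}{\ln R_0}\Big),\qquad J=j_0(h_{\min})\,e^{\gamma[\bK]} .
\]
Here $h_{\min}$ is the smallest value of $h$ among all pairs, $\bK$ is formed with $R=R_0$, and $[\,\cdot\,]$ denotes truncation at $\pm\|K\|_\infty$. The function $J$ is bounded and depends only on the bosons in $B_{R_0}$. It equals one if there are fewer than two of them. If there are exactly two, it equals $f:=j_0e^{\gamma K_{R_0}}$. Note that $\ln R_0=\Lambda(1+o(1))$. On the support of $\Xi$ we have $|\nabla J|\leq C\Lambda/(1+h_{\min})$.

The trial state is $\Phi=JG\prod_i\phi(y_i)$. The probability under $(\Omega\circ S)^2dP$ of finding a boson in $B_{R_0}$ is at most $\rho\int_{B_{R_0}}\phi^2\leq C\Lambda^{-7}$. Hence $\int\Phi^2\to1$.

\subsection{Proof of Proposition~\ref{prop:upper}}

\paragraph{Cancellation of the Bulk Energy.}
Let $\mathsf v=\nabla\phi/\phi$. Integration by parts gives
\begin{align}
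\langle\Phi,(H_N-E_N^0)\Phi\rangle={}&\int\Big(|\nabla(JG)|^2+\gamma\Big|\sum_i\nabla_i(JG)\Big|^2\Big)dP\nonumber\\
&+\int\Big(\sum_iq_i+\sum_{i<j}(V_{ij}-2\gamma\mathsf v_i\cdot\mathsf v_j)-E_N^0\Big)J^2G^2dP .\label{eq:up1}
\end{align}
Consider the kinetic terms of the bosons outside $B_\ell$, the terms $V_{ij}$ with at least one boson outside $B_\ell$, and the term $-E_N^0$. Since $S$ is the identity for $r\geq\ell-1$, these equal the corresponding terms in the energy of $((J\Xi)\circ S^{-1})\,\Omega$ for the gas without impurity. The other terms in that energy are nonnegative. By \eqref{eq:IMS} for $\Omega$ and \eqref{eq:Xi}, their sum is at most
\[
\int\big|\nabla\big((J\Xi)\circ S^{-1}\big)\big|^2\Omega^2\leq C(R_0/b)^{4/3}\int|\nabla J|^2G^2dP+Cb^{-2}.
\]
For the bosons in $B_\ell$ we use $|\nabla_i(JG)|^2\leq(1+\Lambda^{-1})|\nabla_iJ|^2G^2+C\Lambda|\nabla_iG|^2$. With \eqref{eq:DG}, \eqref{eq:PG} and $\rho b_0\asymp\Lambda b^{-2}$, we obtain
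\begin{equation}\label{eq:up2}
\langle\Phi,(H_N-E_N^0)\Phi\rangle\leq\int QG^2dP+o(\rho b_0),
\end{equation}
where, with all sums restricted to the bosons in $B_\ell$,
\[
Q=\Big(1+\frac2\Lambda\Big)|\nabla J|^2+2\gamma\Big|\sum_i\nabla_iJ\Big|^2+\Big(\sum_iq_i+\sum_{i<j}(V_{ij}-2\gamma\mathsf v_i\cdot\mathsf v_j)\Big)J^2 .
\]

\paragraph{Reduction to Independent Bosons.}
Fix the set of bosons in $B_\ell$ and the positions of the others. Let $\bar G$ be the $P$-mean of $G$ over the remaining variables. Since $\phi\asymp bu$ on $B_\ell$, the one- and two-particle inequalities of Lemma~\ref{lem:weights} hold with the weight $\phi^2$. The Poincar\'e inequality tensorizes, so
\begin{equation}\label{eq:Gbar}
\int|G-\bar G|^2dP\leq Cb^2\cD_\ell(G)\to0 .
\end{equation}
On the support of $\Xi$ we have $|Q|\leq C\sum_i|q_i|+C\Lambda^2\sum_{i<j}w_2(y_i,y_j)$. For $F$ supported there, \eqref{eq:q}, \eqref{eq:smallball} and Lemma~\ref{lem:weights}d) give
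\[
\int|Q|F^2dP\leq C\Lambda^8\Big(\cD_\ell(F)+b^{-2}\int F^2dP\Big).
\]
We apply this to $\bar G$ and $G-\bar G$. By Cauchy--Schwarz and \eqref{eq:DG},
\begin{equation}\label{eq:up3}
\Big|\int Q(G^2-\bar G^2)dP\Big|\leq C\Lambda^9b^{-7/3}=o(\rho b_0).
\end{equation}

Under $\bar G^2dP$, given $k=\cN_{B_\ell}$, the bosons in $B_\ell$ are independent with density $\phi^2/|B_\ell|$. The ratio $k/(\rho|B_\ell|)$ is bounded. It tends to one in probability, by \eqref{eq:Gbar} and Proposition~\ref{prop:density}b).

Define the pair function
\[
Q^{(2)}(y,y')=\Big(1+\frac2\Lambda\Big)|\nabla f|^2+2\gamma|\nabla_yf+\nabla_{y'}f|^2+\big(V(y-y')-2\gamma\mathsf v(y)\cdot\mathsf v(y')\big)f^2 .
\]
A term of $Q$ differs from its counterpart in $\sum_iq_i+\sum_{i<j}Q^{(2)}(y_i,y_j)$ only if a further boson lies in $B_{R_0}$. The difference is therefore bounded by
\[
C\sum_{i}\sum_{l\neq i}|q_i|\,\one_{B_{R_0}}(y_l)+C\Lambda^2\sum_{i<j}\sum_{l\neq i,j}w_2(y_i,y_j)\,\one_{B_{R_0}}(y_l).
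\]
The means of $|q|$, $w_2$ and $\one_{B_{R_0}}$ are $O(b^{-2})$, $O(\Lambda^2b^{-2})$ and $O(\Lambda^{-8})$, respectively. So the mean of the difference is $O(\Lambda^{-1}b^{-2})$. We conclude that
\begin{equation}\label{eq:up4}
\int Q\bar G^2dP=(1+o(1))\,\rho\int q\phi^2+(1+o(1))\,\frac{\rho^2}2\int_{B_\ell^2}Q^{(2)}\phi(y)^2\phi(y')^2+o(\rho b_0).
\end{equation}

\paragraph{The Pair Energy.}
Outside $B_{R_0}^2$ we have $f=1$. There the recoil term integrates to zero by oddness, and $V$ contributes $O(b^4/R_0)$. On $B_{R_0}^2$ we have $\phi=bu$ and $\mathsf v=v$. The following errors are all $O(\Lambda^{-2})$, with integrals taken over $B_{R_0}^2$ against $\sigma^2$.
\begin{itemize}
\item Since $\int|\nabla f|^2\leq C/\Lambda$, we may drop the gradient terms with coefficients $2/\Lambda$ and $2\gamma$.
\item Since $|f|\leq C\ln(2+h)/\Lambda$ and $u^4\ln^2(2+r)$ is integrable, we may drop $Vf^2$.
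\item We may replace $v$ by $v_{R_0}$. Indeed, the difference of the potentials is odd and supported in $\{h\geq R_0/2\}$, while $f^2=j_0^2\,(1+O(\gamma rr'/h^2))$.
\item After applying \eqref{eq:conj}, we may drop $\gamma\cR$, because $\cR$ is odd and $\int|\cR|\leq C$. We may also replace $e^{2\gamma K_{R_0}}$ by one.
\end{itemize}
It remains to evaluate $\int(|\nabla j_0|^2-\gamma^2|\nabla K_{R_0}|^2j_0^2)\,d\sigma^2$. The regions $\min(r,r')\leq1$, $h\leq3$ and $h\geq R_0/2$ contribute $O(\Lambda^{-2})$. Elsewhere we use polar coordinates and Lemma~\ref{lem:K}a). This gives
\[
\int_{B_\ell^2}Q^{(2)}\phi(y)^2\phi(y')^2=\frac{8\pi^3b^4}{\Lambda}\Big(\int_0^1(j'^2-\tau^2j^2)\,dt+o(1)\Big)=\frac{8\pi^3b^4}\Lambda\big(g(\tau)+o(1)\big).
\]
We have $\rho^2b^4/\Lambda=\beta^4\rho b_0$. Combining this with \eqref{eq:q} and \eqref{eq:up2}--\eqref{eq:up4}, we find
\[
\limsup\frac{\Ep}{\rho b_0}\leq e_{\kappa,\tau}(\beta)+O(1/D).
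\]
The limit $D\to\infty$ completes the proof. \qed

\appendix

\section{Weighted Inequalities}\label{app:weights}

\begin{lemma}\label{lem:weights}
Let $F\in H^1(B_R^k)$, with $R\geq1$ in a) and $R\geq4$ otherwise.
\begin{itemize}
\item[a)] If $\bar F$ is the $\sigma^k$-mean of $F$, then $\|F-\bar F\|^2\leq CR^2\cD(F)$. For $k=1$ and $1\leq s\leq R$,
\begin{equation}\label{eq:smallball}
\int_{B_s}F^2d\sigma\leq C\,\frac sR\,\big(\|F\|^2+R^2\cD(F)\big).
\end{equation}
\item[b)] For $k=2$: $\int w_1F^2d\sigma^2\leq C\,\cE(F)$.
\item[c)] For $k=3$: $\int(1+\max_i|y_i|)^{-2}F^2d\sigma^3\leq C\big(\cD(F)\ln R+R^{-2}\|F\|^2\big)$.
\item[d)] For $k=2$: $\int w_2F^2d\sigma^2\leq C(\ln R)^4\big(\cD(F)+R^{-2}\|F\|^2\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k=1$, and let $f(r)$ be the spherical mean of $F$. The spectral gap of $S^2$ gives $\int_{B_s}|F-f|^2d\sigma\leq\int_{B_s}r^2|\nabla F|^2d\sigma$. For $r\geq1$ we have $d\sigma=dr\,d\hat y$, so $|f(r)-f(1)|^2\leq r\int_{B_r}|\nabla F|^2d\sigma$. On $B_1$ we use the ordinary Poincar\'e inequality for $f-f(1)$. Hence
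\begin{equation}\label{eq:basic}
\int_{B_s}|F-f(1)|^2d\sigma\leq Cs^2\int_{B_s}|\nabla F|^2d\sigma,\qquad 1\le s\le R .
\end{equation}
The case $s=R$ gives the Poincar\'e inequality, which tensorizes. It also gives $Rf(1)^2\leq C(\|F\|^2+R^2\cD(F))$, and thus \eqref{eq:smallball}.

For the other parts, write $\cD=\cD(F)$ and let $\mathsf M(s)$ be the root mean square of $F$ over $B_s^k$. By a),
\begin{equation}\label{eq:dyadic}
|\mathsf M(s)-\mathsf M(s')|\leq Cs^{1-k/2}\cD^{1/2},\qquad1\leq s\leq s'\leq\min\{2s,R\}.
\end{equation}
Sums below run over the radii $2^{-l}R\geq1$, $l\ge0$. For $k=2$ and $s\leq s'$, \eqref{eq:smallball} gives
\begin{equation}\label{eq:rect}
\int_{B_s\times B_{s'}}F^2d\sigma^2\leq Css'\big(\mathsf M(s')^2+\cD\big).
\end{equation}

\emph{Part b).} Since $V(y-y')\geq c$ on an open subset of $B_2^2$, a) yields $\mathsf M(2)^2\leq C\cE(F)$. By \eqref{eq:dyadic}, $\mathsf M(s)^2\leq C\ln^2(2s)\,\cE(F)$. By \eqref{eq:rect}, the left-hand side of b) is at most $C\sum_ss^{-1}(\mathsf M(s)^2+\cD)\le C\cE(F)$.

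\emph{Part c).} By \eqref{eq:dyadic}, $\mathsf M(s)\leq\mathsf M(R)+Cs^{-1/2}\cD^{1/2}$. The left-hand side is at most $C\sum_ss\,\mathsf M(s)^2\leq C(R\,\mathsf M(R)^2+\cD\ln R)$.

\emph{Part d).} By \eqref{eq:dyadic}, $\mathsf M(s)\leq\mathsf M(R)+C\cD^{1/2}\ln R$. By \eqref{eq:rect}, the first term of $w_2$ contributes at most $C\sum_{s\leq s'}(\mathsf M(s')^2+\cD)$, which has the claimed size. For the second term, fix $y'$ and let $s=\min\{R,2+2r'\}$. Then
\[
\int_{B_R} V(y-y')F^2d\sigma(y)\leq C\int_{B_s}\big(|\nabla_yF|^2+s^{-2}F^2\big)d\sigma(y).
\]
For $r'\leq4$ this is immediate. Otherwise it follows from the Sobolev inequality on the annulus $\{s/4\leq r\leq s\}$, where $u\asymp1/s$. Finally, $s^{-2}\leq C(1+r)^{-1}(1+r')^{-1}$ for $r\le s$, so the bound for the first term applies again.
\end{proof}

\section{Proof of Lemma~\ref{lem:cube}}\label{app:cube}

We use Dyson's lemma in the form of \cite[Lemma~2.5]{LSSY}. Let $U\geq0$ be radial, with $U=0$ on $B_1$ and $\int U=4\pi$. If $\mathcal B\subset\BR^3$ is convex and contains the origin, then
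\begin{equation}\label{eq:Dyson}
\int_{\mathcal B}\big(|\nabla F|^2+\tfrac12VF^2\big)\geq a\int_{\mathcal B}UF^2\qquad\text{for all }F\in H^1(\mathcal B).
\end{equation}

\paragraph{Part a).}
Let $k\ge2$. Denote averages over $\Box^k$ by $\langle\,\cdot\,\rangle$, and normalize $\langle\psi^2\rangle=1$. Constants may depend on $k$ and on the bound for $|X|^2s^3$. We may assume $s^{-3k}\cF_X(\psi)\leq Cs^{-3}$. By symmetry, $\langle|\nabla\psi|^2\rangle\leq Cs^{-3}$. The Poincar\'e inequality then gives $\langle|\psi-1|^2\rangle\to0$. Set
\[
\Theta=\Big(s^{-3}\int_\Box\psi^2dy_1\Big)^{1/2},\qquad\tilde\psi=\min\{\psi,\Theta\}.
\]
Both functions tend to one in mean square, and $\langle|\nabla\Theta|^2\rangle\leq Cs^{-3}$.

The minimum in $\cF_X$ is attained at $p=\nabla_j\Theta/\Theta$. For small fixed $\eta>0$,
\begin{align*}
|\nabla_j\psi-p\psi|^2=\Theta^2|\nabla_j(\psi/\Theta)|^2&\geq\Theta^2|\nabla_j(\tilde\psi/\Theta)|^2\geq(1-\eta)|\nabla_j\tilde\psi|^2-\eta^{-1}|\nabla_j\Theta|^2,\\
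|\nabla_1\psi-X\psi|^2&\geq(1-\eta)|\nabla_1\psi|^2-\eta^{-1}|X|^2\psi^2 .
\end{align*}
We use the first bound on $\{|y_1-y_j|\leq\eta s\}$ and the second on the union of these sets. Elsewhere we bound the left-hand sides by zero. Since $\Theta$ does not depend on $y_1$, the negative terms have average at most $(C\eta^2+o(1))s^{-3}$.

Let $U$ be constant on $\{1\leq r\leq\eta s\}$ and zero elsewhere. Apply \eqref{eq:Dyson} to $\tilde\psi$ in the variable $y_j$, on $\Box\cap\{|y_j-y_1|\le\eta s\}$. This uses one half of $V_{1j}\psi^2$. With the other half, apply it to $\psi$ in the variable $y_1$, on the intersection of $\Box\cap\{|y_1-y_j|\le\eta s\}$ with the Voronoi cell $\mathcal V_j$ of $y_j$ among $y_2,\dots,y_k$. We obtain
\[
s^{-3k}\cF_X(\psi)\geq(1-\eta)\,a\sum_{j\geq2}\Big\langle U(y_1-y_j)\big(\tilde\psi^2+\one_{\mathcal V_j}(y_1)\psi^2\big)\Big\rangle-(C\eta^2+o(1))s^{-3}.
\]
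Since $s^3U\leq C\eta^{-3}$, we can replace $\psi$ and $\tilde\psi$ by one in the limit. The right-hand side is then at least $(8\pi a(k-1)-C\eta-o(1))s^{-3}$. Let $\eta\to0$.

\paragraph{Part b).}
We follow the cell method of \cite{LY98}. Let $\mathsf E(k,s)$ be the Neumann ground state energy of $k$ bosons in $\Box$. By symmetry,
\[
\mathsf e_X(k)\geq\tfrac12\mathsf E(k,s)-k|X|^2,\qquad \mathsf e_0(2)\leq2\mathsf E(2,s).
\]
Choose $s_0\leq1$ such that $V\geq c$ on $B_{4s_0}$. By a), and since $\mathsf E(2,s)$ is positive and continuous in $s$, we have $\mathsf E(2,s)\geq cs^{-3}$ for all $s\geq s_0$. Superadditivity gives $\mathsf E(k,s)\geq c(k-1)s^{-3}$.

Let $k\geq2$ and $l=\lfloor(k/2)^{1/3}\rfloor$. If $s/l\geq s_0$, divide $\Box$ into $l^3$ equal cubes. Neumann bracketing yields
\[
\mathsf E(k,s)\geq c\,(k-l^3)\,l^3s^{-3}\geq c\,k^2s^{-3}.
\]
Otherwise, divide $\Box$ into $l_0^3$ equal cubes, where $l_0=\lfloor s/s_0\rfloor<l$. At least $\frac12(k^2/l_0^3-k)\geq k^2/(4l_0^3)$ pairs share a cube, and $V\geq c$ for each such pair. This again gives $\mathsf E(k,s)\geq ck^2s^{-3}$. \qed

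\end{document}
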